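\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assm}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}
\title{A necessary and sufficient condition for hard edge universality of covariance matrices without moments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We locate the boundary of the Gaussian universality class at the hard edge. Let $X$ be an $n\times n$ matrix with i.i.d. symmetric entries whose tail is slowly varying, so that no moment of positive order is finite. Under a smoothness assumption on the tail, we prove that the smallest singular values of $X$ have the Gaussian limit law, up to a common scale factor, if and only if
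$\limsup_{t\to\infty}(\log t)^{-1/2}\log\P(|x_{11}|>t)\le-2$.
The proof compares different laws for one row through a positive definite logarithmic energy. It uses neither moment matching nor Dyson Brownian motion.
\end{abstract}

\section{Introduction}

The extreme eigenvalues of a sample covariance matrix $XX^*$ have limit laws that depend very little on the distribution of the entries. A basic problem is to find exactly how far this universality extends. At the largest eigenvalue the answer is known. Lee and Yin \cite{LY} for Wigner matrices, and Ding and Yang \cite{DY} for covariance matrices, showed that the Tracy--Widom law holds if and only if $t^4\P(|x_{11}|>t)\to0$. Ding and Yang remarked that no corresponding criterion had even been conjectured at the other end of the spectrum.

The smallest eigenvalue is much less sensitive to heavy tails. For rectangular matrices, two moments determine its location \cite{Ti}, and for symmetric power tails its fluctuations change from Tracy--Widom to Gaussian at the index $8/3$ \cite{BLX}. For square matrices the left edge is a true hard edge. Edelman \cite{Ed} found the law of the least singular value in the Gaussian case. Tao and Vu \cite{TV} proved universality under a high moment assumption, and Che and Lopatto \cite{CL} treated sparse matrices. Building on \cite{ALY}, Louvaris \cite{Lo} proved universality for symmetric $\alpha$-stable entries, for all $\alpha\in(0,2)$ outside a countable set. Hence the boundary of the universality class should be sought among tails heavier than every power. For such tails, global spectral laws of self-normalized matrices were studied in \cite{HL}, but we know of no result on the hard edge.

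In this paper we find that boundary. Informally, our result is the following.

\medskip
{\it For symmetric entries with a smooth, slowly varying tail, the smallest singular values of $X$ have the Gaussian limit law, up to scale, if and only if}
\begin{equation}\label{cond}
\limsup_{t\to\infty}\frac{\log\P(|x_{11}|>t)}{\sqrt{\log t}}\le-2 .
\end{equation}

The precise statement is Theorem \ref{main}. For example, the tail $\exp(-c(\log t)^\gamma)$ gives universality when $\gamma>1/2$ and does not when $\gamma<1/2$. When $\gamma=1/2$, it gives universality exactly for $c\ge2$.

The threshold can be understood heuristically. We have $\|X^{-1}\|_{HS}^2=\sum_id_i^{-2}$, where $d_i$ is the distance from row $i$ to the span of the others. If $2a$ is the local tail index at the quantile $1/n$, then $d_i^{-2}$ behaves like the power $1/a$ of an exponential variable. As in the random energy model \cite{BBM}, the largest of $n$ such terms is negligible in their sum exactly when $\liminf a\log n\ge1$. This is (\ref{cond}).

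The proof has three ingredients. The first is a local law on the scale of finitely many singular values. It combines a sampling identity of the kind used in geometric optimization \cite{GW} with a Gaussian representation of heavy-tailed quadratic forms, used for stable entries in \cite{BG}. It already gives the necessary part. The second ingredient is a comparison principle. Giving one row an unusual law hardly changes the law of the set of rows. Since the kernel $-\log\sin^2$ is positive definite \cite{Sc}, this forces ordinary and unusual rows to have the same distribution of directions on the null space of the other rows. The third ingredient shows that the coordinates of null vectors have a stable profile, which lets us design an unusual row that is nearly Gaussian. Here we use a double counting argument inspired by the cavity method for random matchings \cite{Wa}. The final reduction to a small Gaussian block follows Tao and Vu \cite{TV}.

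This paper is organized as follows. Section \ref{s2} states the main theorem. Section \ref{s3} introduces the notations and the main tools, and Section \ref{s4} deduces the theorem from them. The comparison principle and the Gaussian approximation are proved in Section \ref{s5}, and the estimates for rectangular matrices in Section \ref{s6}. The local law is proved in Appendix \ref{app}.

\begin{rem}
The scale factor in our theorem is allowed to be random, and we do not identify a deterministic one. The necessary part concerns the joint law of all the smallest singular values. We do not determine the limit when (\ref{cond}) fails.
\end{rem}

\noindent{\bf Conventions.} Positive constants $c,C$ may change from line to line, and $A\lesssim B$ means $A\le CB$. We write $xQx$ for the quadratic form of $Q$ at a vector $x$, and $\cos_Q(x,y)$ for the cosine of the angle in the seminorm of $Q\ge0$. The pseudo-inverse of $B$ is $B^+$. The symbol $o_k(1)$ denotes a quantity that tends to $0$ in probability when first $n\to\infty$ and then $k\to\infty$.

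\section{Definitions and main result}\label{s2}

\subsection{Matrices with slowly varying tails}

Let $X$ be an $n\times n$ matrix whose entries are independent copies of a real random variable $\xi$. Denote its singular values by $s_1\le s_2\le\dots\le s_n$.

\begin{assm}\label{assm}
The law of $\xi$ is symmetric and has a bounded density. The function $H(u):=-\log\P(|\xi|>e^u)$ is $C^3$ for large $u$, and as $u\to\infty$,
\[
\frac{uH'(u)}{H(u)}\to\gamma\in(0,1),\qquad u^2H''(u)=O(H(u)),\qquad u^3H'''(u)=O(H(u)).
\]
\end{assm}

\subsection{The Gaussian hard edge}

For a $k\times k$ standard Gaussian matrix $Z$, the rescaled singular values $\sqrt k\,s_i(Z)$ converge jointly in law to the points $0<\zeta_1<\zeta_2<\cdots$ of the real Bessel process \cite{RR}. The first point has Edelman's law $\P(\zeta_1>t)=e^{-t-t^2/2}$ \cite{Ed}. We also use the standard fact that $\zeta_m/m$ converges in probability to a positive constant; see \cite{Ho}.

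\subsection{Main result}

\begin{thm}\label{main}
Suppose Assumption \ref{assm} holds.
\begin{itemize}
\item {\bf Sufficient condition}: If (\ref{cond}) holds, there are positive random variables $b_n$ such that, for every fixed $r$,
\begin{equation}\label{suff}
(b_ns_1,\dots,b_ns_r)\Rightarrow(\zeta_1,\dots,\zeta_r).
\end{equation}
In particular,
\begin{equation}\label{ratio}
(s_2/s_1,\dots,s_r/s_1)\Rightarrow(\zeta_2/\zeta_1,\dots,\zeta_r/\zeta_1).
\end{equation}
\item {\bf Necessary condition}: If (\ref{cond}) fails, then (\ref{ratio}) fails for some $r$. Hence no normalization $b_n$, deterministic or random, gives (\ref{suff}) for all $r$.
\end{itemize}
\end{thm}

\section{Basic notations and tools}\label{s3}

\subsection{Notations}

Put $L:=\log n$, define $u_n$ by $H(u_n)=L$, and set
\[
a:=\tfrac12H'(u_n),\qquad \theta_n:=aL=(\gamma+o(1))\frac{H(u_n)^2}{2u_n}.
\]
Considering separately $\gamma>1/2$, $\gamma=1/2$ and $\gamma<1/2$, we see that (\ref{cond}) is equivalent to $\liminf\theta_n\ge1$. We work along a sequence of $n$ on which
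\[
\min\{\theta_n,1\}\to\beta\in[0,1].
\]
Since $a=L^{1-1/\gamma+o(1)}$, we can fix $c_0\in(0,1/2)$ with $a\le L^{-2c_0}$. Let
\[
\varepsilon:=L^{-c_0},\qquad\Lambda:=\varepsilon L,\qquad\eta_*:=e^{-\Lambda/a}.
\]
Note that $n=e^{o(\Lambda)/a}$. A quantity is \emph{negligible} if it is $O(L^{-D})$ for every $D$; examples are $e^{-c\Lambda}$ and $e^{-c/a}$.

From now on we divide all entries by $e^{u_n}$. For $|\log t|\le C\Lambda/a$, an entry $x_{11}$ then satisfies
\begin{equation}\label{tail}
n\P(x_{11}^2>t)=t^{-a(1+O(\varepsilon))},\qquad-\frac{d\log\P(x_{11}^2>t)}{d\log t}=a(1+O(\varepsilon)).
\end{equation}
For $k\in\mathbb Z$, let $B_k$ consist of the first $n-k$ rows of an i.i.d. array with $n$ columns, so that $B_0=X$. All results below also hold with $n+O(1)$ columns and for transposes. A \emph{fresh} row $x$ is an independent row with i.i.d. entries, and $\E_x$ is the expectation over it. We write $B^{(i)}$ for $B$ without its row $x_i$, and $B^{(j)}$ for $B$ without its column $y_j$.

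\begin{defn}[Green functions]
For a matrix $B$ and $\eta>0$, let
\[
R(B,\eta):=(B^*B+\eta^2)^{-1},\qquad\Pi(B,\eta):=\eta^2R(B,\eta),\qquad\kappa(B,\eta):=\tr\Pi(B^*,\eta).
\]
Let $P(B)=\Pi(B,0)$ be the projection on $\ker B$, and $G(B):=(BB^*)^{-1}$. For $R\ge0$, let
\[
\varphi(R):=n\,\E_x\frac1{1+xRx},\qquad\lambda(R):=\E_x\log xRx .
\]
Finally, $\eta_K(B):=\inf\{\eta:\kappa(B,\eta)\ge K\}$, and $\bar\eta_K$ is the power of $2$ in $[\eta_K,2\eta_K)$.
\end{defn}

Thus $\kappa$ is a smoothed count of the singular values below $\eta$. The Schur complement formula gives
\begin{equation}\label{schur}
\Pi(B^*,\eta)_{ii}=\frac1{1+x_iR(B^{(i)},\eta)x_i},\quad
G(B)_{ii}=\frac1{x_iP(B^{(i)})x_i},\quad
P(B)_{jj}=\frac1{1+y_jG(B^{(j)})y_j}.
\end{equation}
We use the following facts freely. The quantities $\Pi$, $\kappa$ and $\varphi(R)$ increase with $\eta$, and $\kappa(B,t\eta)\le t^2\kappa(B,\eta)$ for $t\ge1$. Adding a row decreases $R$. Adding a row or deleting a column increases $\kappa$ by an amount in $[0,1]$. Also, $\P_x(xRx\le\sqrt n)\le2\varphi(R)/\sqrt n$.

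\subsection{Main tools}

\begin{lem}[A priori bounds]\label{apriori}
For $2\le k\le\sqrt n$, we have $\|G(B_k)\|\le\eta_*^{-2}$ outside an event of negligible probability. For $3\le k\le\sqrt n$ and each $j$, the same holds for the bound $P(B_k)_{jj}\ge\eta_*^5$.
\end{lem}

By interlacing, $\eta_K(B_k)\ge\eta_*^2$ with probability $1-o(1)$ whenever $k\ge0$ and $K\ge4$.

\begin{thm}[Local law]\label{local}
For every $\delta>0$ there is $K_0$ with the following property. Fix $K_1>K_0$, and let $B$ have both dimensions $n+O(1)$. For large $n$, with probability at least $1-\delta$, $B$ is \emph{regular} in the following sense. Here $\eta\ge\eta_*^2$ is any value with $\kappa(B,\eta)\in[K_0,K_1]$.
\begin{itemize}
\item[(1)] $|\varphi(R(B,\eta))/\kappa(B,\eta)-1|\le\delta$.
\item[(2)] Suppose $\beta>0$. Let $(R,\kappa)$ and $(R',\kappa')$ come from two regular matrices with the same number of columns, at two such values of $\eta$. If $R\ge cR'$ for a fixed $c>0$, then
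\begin{equation}\label{pin}
\left|\lambda(R)-\lambda(R')-\beta^{-1}\log(\kappa'/\kappa)\right|\le\delta .
\end{equation}
\end{itemize}
\end{thm}

The next two results hold on both sides of the threshold.

\begin{lem}[Comparison of directions]\label{transfer}
Fix $k\ge3$ and $K\ge4$. Let $\Pi=\Pi(B_k,\eta)$ with $\eta=0$ or $\eta=\bar\eta_K$. For a vector $o$, let $\mathcal C(o)$ be the projection on $\Pi^{1/2}o$. Then
\[
\Big\|\E_x\mathcal C(x)-\frac1n\sum_j\mathcal C(e_j)\Big\|_{HS}\to0\quad\text{in probability.}
\]
\end{lem}

\begin{thm}[Gaussian approximation]\label{gauss}
Fix $k\ge3$ and $K\ge4$, and let $\Pi=\Pi(B_k,\bar\eta_K)$. There is a centered Gaussian vector $g$, with covariance depending on $B_k$ and $\E_g\,g\Pi g=1$, with the following property. Take finitely many fresh rows, normalized by $x_b\Pi x_b=1$, and finitely many statistics
\begin{equation}\label{stat}
\langle x_b,\Pi^{1/2}v\rangle,\qquad x_b\Pi^{1/2}(c+D)\Pi^{1/2}x_{b'},\qquad |v|+|c|+\|D\|_{HS}\le C.
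\end{equation}
Given $B_k$, the Prokhorov distance between their joint law and the corresponding law for normalized independent copies of $g$ tends to $0$ in probability, uniformly in $v,c,D$.
\end{thm}

The tail condition enters the sufficient part through the last tool.

\begin{thm}[Rectangular matrices]\label{rect}
Suppose $\beta=1$, and let all quantities refer to $B=B_k$.
\begin{itemize}
\item[(1)] For a fresh row $x$ and fixed $M\ge4$,
\begin{gather}
\|G\|=o_k(1)\tr G,\qquad|xB^+|^2=o_k(1)\,xPx\,\tr G,\label{stable}\\
\eta_M^2\tr G=M+o_k(1),\qquad x\Pi(B,\bar\eta_M)x=(1+o_k(1))\,xPx.\label{PiP}
\end{gather}
\item[(2)] For every $\delta>0$ there is $M_0$ such that, for fixed $k\ge3$ and $K>M\ge M_0$, we have $\eta_K\le C(k,K)\eta_M$ with probability at least $1-\delta$ for large $n$.
\end{itemize}
\end{thm}

\section{Proof of the main result}\label{s4}

\begin{proof}[Proof of the necessary condition]
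Suppose (\ref{ratio}) holds for every $r$, and take a sequence of $n$ with $\beta<1$. We first claim that, for fixed $C$ and uniformly in $\eta$ with $\kappa(X,\eta)\in[K/C,CK]$,
\begin{equation}\label{growth}
\kappa(X,2\eta)\ge(2-o_K(1))\,\kappa(X,\eta).
\end{equation}
By (\ref{ratio}), $s_m/s_K=m/K+o_K(1)$ uniformly for $m\le AK$, where $A$ is any large constant. Since $\eta\le s_{\lceil 2CK\rceil}$, the ratio $y=\eta/s_K$ is bounded. The terms $m\le AK$ of $\kappa=\sum_m\eta^2/(s_m^2+\eta^2)$ add up to $K(y\arctan(A/y)+o_K(1))$. Each remaining term at least doubles when $\eta$ doubles. Letting $A\to\infty$ proves (\ref{growth}). It also holds in dimension $n+O(1)$, and by interlacing after adding one column.

If $\beta=0$, Lemmas \ref{slope} and \ref{shape}(1) give $\varphi(R/4)\le(1+o(1))\varphi(R)+o(1)$. Since $R(X,2\eta)\ge R(X,\eta)/4$, this contradicts (\ref{growth}) and Theorem \ref{local}(1).

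Now let $0<\beta<1$. Fix $\eta=\eta_K(X)$, put $X_0=X$, and obtain $X_{t+1}$ from $X_t$ by adding a fresh column $y$ and then a fresh row $x$. Consider
\[
\mathcal D_t:=\sum_m\log\frac{s_m(X_t)^2+4\eta^2}{s_m(X_t)^2+\eta^2}\in[0,3\kappa(X_t,\eta)].
\]
With $X_t'=(X_t,y)$, the rank one determinant formula gives
\[
\mathcal D_{t+1}-\mathcal D_t=\log4+\log\frac{1+yR(X_t^*,2\eta)y}{1+yR(X_t^*,\eta)y}+\log\frac{1+xR(X_t',2\eta)x}{1+xR(X_t',\eta)x}.
\]
Each of the last two terms lies in $[-\log4,0]$. Suppose the matrix in it is regular and satisfies (\ref{growth}). Then its conditional mean is at most $-\beta^{-1}\log2+o_K(1)$, by (\ref{pin}).

Put $c_*=(\beta^{-1}-1)\log4$ and $T=\lceil10K/c_*\rceil$. Choose $i$ with $2^{i-1}>10/c_*+2$, and let $\tau$ be the first $t$ with $\kappa(X_t,\eta)<4^{-i}K$. One step changes $\kappa$ by at most $1$. Hence
\[
-3K\le\E(\mathcal D_{\tau\wedge T}-\mathcal D_0)\le-c_*\E(\tau\wedge T)+o_K(1)K,
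\]
so $\P(\tau<T)\ge1/2$ for large $K$ and $n$. On this event $\kappa(X_\tau,2^i\eta)<K$. But iterating (\ref{growth}) gives $\kappa(X_\tau,2^i\eta)\ge2^{i-1}K-T>K$ outside an event of probability $o_K(1)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of the sufficient condition]
Here $\beta=1$. Fix $\delta>0$. Choose $M$ large, then $l_0$ large, and finally a much larger even integer $k$. The estimates below hold for large $n$ outside events of probability $O(\delta)$. Implicit constants may depend on $\delta,M,l_0$, but not on $k$.

Write $B=B_k$, $\eta=\bar\eta_M(B)$, $P_l=P(B_l)$ and $G_l=G(B_l)$. Let the columns of $V$ be an orthonormal basis of $\ker B$. Let $g$ be given by Theorem \ref{gauss}, and put $\langle Q\rangle:=\E_g\,gQg$. We repeatedly use that, for $Q\ge0$,
\begin{equation}\label{quad}
\P(gQg\le t\langle Q\rangle)\le C\sqrt t,\qquad\P(gQg\ge\langle Q\rangle/t)\le t.
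\end{equation}
By Anderson's inequality, the first bound survives a deterministic shift of $g$. Define
\[
z=gV,\qquad u=gB^+=z\Gamma+\tilde u,
\]
where $\tilde u$ is independent of $z$. Let $\Sigma$ and $\Xi$ be the covariances of $z$ and $\tilde u$. By (\ref{PiP}), $\tr\Sigma=\langle P_k\rangle\ge1/2$.

We have $\eta^2B^+B^{+*}=\Pi^{1/2}(1-P_k+\eta^2B^+B^{+*})\Pi^{1/2}$. So Theorem \ref{gauss} applies to the vectors $x_bV$, and to linear functionals and inner products of the vectors $\eta x_bB^+$. For these statistics we may write $x_b=\Theta_bg_b$, with scalars $\Theta_b$ and independent copies $g_b$ of $g$, up to errors that vanish as $n\to\infty$. Moreover $\Theta_b^{-2}=o(\eta^{-2})$, since $x_bR(B,\eta)x_b\ge\sqrt n$. For a family of rows, let $Z,U,\tilde U$ be the matrices with rows $z_b,u_b,\tilde u_b$.

\smallskip
\noindent{\it Step 1: $\Sigma$ is non-degenerate.} We show that, for fixed $k$, the least eigenvalue of $\Sigma$ is bounded below in probability as $n\to\infty$. Let $w\in\ker B$ be the corresponding unit vector. Let $T=B_{-l}$, which adds $t=k+l$ rows to $B$, and let $\eta'=\eta_K(B)$, with $l$ and $K$ large. Apply the Woodbury formula, and bound a positive $t\times t$ matrix by $t$ times its diagonal. This gives
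\[
\frac{s_1(T)^2}{s_1(T)^2+\eta'^2}\le1-w\Pi(T,\eta')w\le t\sum_{b=1}^t\frac{\langle x_b,w\rangle^2}{x_b\Pi(T^{(b)},\eta')x_b}.
\]
The left side is bounded below by Theorem \ref{rect} applied to $T^*$. By (\ref{pin}) and Markov's inequality, each denominator is at least a constant times $x_b\Pi(B,\eta')x_b\ge x_bP_kx_b$. Both statements hold outside events of arbitrarily small probability. Hence $\max_b\cos^2_{P_k}(x_b,w)$ is bounded below, and (\ref{quad}) proves the claim. Consequently the Gaussian approximation passes to the inverses and null spaces of $Z$ used below.

\smallskip
\noindent{\it Step 2: a lower bound on $\tr\Xi$.} We claim that, for each $l_0\le l\le k$,
\begin{equation}\label{star}
\langle P_l\rangle\tr G_l\lesssim\langle P_{l_0}\rangle\tr G_{l_0}\lesssim k\tr\Xi .
\end{equation}
Let $\Pi_l=\Pi(B_l,\eta_M(B_l))$. Then $\Pi_{l_0}\le\Pi_l\le\Pi(B,\eta)$, and these forms are of the type (\ref{stat}); see (\ref{Piratio}). By Theorem \ref{rect}(2), we may apply (\ref{pin}) with $\kappa=\kappa'=M$. With (\ref{PiP}) it gives
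\[
\E_x\log\frac{x\Pi_lx}{x\Pi_{l_0}x}=2\log\frac{\eta_M(B_l)}{\eta_M(B_{l_0})}+O(1)=\log\frac{\tr G_{l_0}}{\tr G_l}+O(1).
\]
The integrand is nonnegative. By Fatou's lemma and (\ref{quad}), the left side is therefore at least $\log(\langle\Pi_l\rangle/\langle\Pi_{l_0}\rangle)-C$. Now $\langle\Pi_l\rangle\ge\langle P_l\rangle$, while $\langle\Pi_{l_0}\rangle\lesssim\langle P_{l_0}\rangle$ by (\ref{PiP}). This proves the first inequality.

For the second, take $T=B_{-l_0}$, a fresh row $x=\Theta g$, and $\eta'=\eta_{M}(B_{l_0})$. By (\ref{pin}) and (\ref{PiP}),
\[
x(T^*T)^{-1}x\ge xR(T,\eta')x\gtrsim xR(B_{l_0},\eta')x\ge\eta'^{-2}xP_{l_0}x\gtrsim\Theta^2\langle P_{l_0}\rangle\tr G_{l_0}.
\]
The left side is the least squared norm of a coefficient vector expressing $x$ through the rows of $T$. Use the $k+l_0$ rows of $T$ outside $B$, and put $c=zZ^+$. Then
\[
x/\Theta=\sum_bc_bx_b/\Theta_b+(\tilde u-c\tilde U)B,\qquad\E|c|^2=\frac k{l_0-1}.
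\]
Thus $\Theta^{-2}x(T^*T)^{-1}x\lesssim k\tr\Xi+o(\eta^{-2})$. The error can be absorbed by Step 1 and (\ref{PiP}), and (\ref{star}) follows.

\smallskip
\noindent{\it Step 3: $\|\Xi\|=o_k(1)\tr\Xi$.} Let $l=k/2$, and use the $k/2$ rows of $B_l$ outside $B$. On the coordinates indexed by the rows of $B$, we have $V^*B_l^+=-Z^+U$. If $e$ is a top eigenvector of $\Xi$, then (\ref{quad}) gives
\[
\|G_l\|\ge|Z^+Z\Gamma e+Z^+\tilde Ue|^2\gtrsim\|\Xi\|\tr(ZZ^*)^{-1}=\|\Xi\|\sum_b\frac1{g_bP(B_l^{(b)})g_b}.
\]
By interlacing and (\ref{stable}), $\tr G(B_l^{(b)})\ge\tr G_l/2$. By exchangeability and (\ref{star}) for $l+1$, at least half of the denominators are $\lesssim k\tr\Xi/\tr G_l$. Hence $\|\Xi\|/\tr\Xi\lesssim\|G_l\|/\tr G_l=o_k(1)$.

\smallskip
\noindent{\it Step 4: isotropy.} Fix $l\ge3$ and let $T=B_{-l}$. Its left null vectors are
\[
\omega_c=\big(-c\tilde U,\ (c_b/\Theta_b)_b\big),\qquad c\in\mathbb R^{k+l},\quad cZ=0 .
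\]
The admissible $c$ form a uniformly random $l$-dimensional subspace, independent of $\tilde U$. By Step 3, the map $c\mapsto\omega_c/\sqrt{\tr\Xi}$ is an isometry on it up to $o_k(1)$. Consider the coordinate functionals of two of the new rows. Their angle on the left null space does not depend on the $\Theta_b$. As $k\to\infty$, it becomes the angle between two independent uniform directions in $\mathbb R^l$. By exchangeability its law does not depend on $k$, and $\delta$ is arbitrary. After transposing, we obtain
\[
\lim_{n\to\infty}\E\cos^2_{P_l}(e_1,e_2)=1/l\qquad\text{for every fixed }l\ge3.
\]
We use this with $l=k$. By Lemma \ref{transfer}, the matrix $\E_x\mathcal C(x)$ on $\ker B$, which has trace one, has mean squared Hilbert--Schmidt norm $1/k+o(1)$. So it converges to $I/k$. The matrix $\E z^*z/|z|^2$ is scalar only if $\Sigma$ is scalar. Hence $\Sigma/\tr\Sigma\to I/k$ in probability.

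\smallskip
\noindent{\it Step 5: conclusion.} Rescale $g$ so that $\Sigma\to I$. For the last $k$ rows of $X$, the matrix $Z$ is then a standard Gaussian matrix independent of $\tilde U$, and
\[
X^{-1}=(B^+-V\Gamma,\ 0)-VZ^{-1}\big(\tilde U,\ -\diag(\Theta_b^{-1})\big).
\]
By (\ref{star}), $\|B^+\|^2\le\tr G_k\lesssim\tr\Xi$. By (\ref{stable}), (\ref{quad}) and (\ref{star}), $\|\Gamma\|_{HS}^2\le\E|u|^2=o_k(1)k\tr\Xi$. The diagonal block is negligible as $n\to\infty$. Write $\tilde U\tilde U^*=(I+\Delta)\tr\Xi$. Up to symmetry, the entries of $\Delta$ are centered and uncorrelated, with variance at most $2\|\Xi\|/\tr\Xi$. Also $\|Z^{-1}\|_{HS}^2\lesssim k$, by Edelman's law, interlacing, and the inverse Wishart mean for $Z$ with three rows removed. Step 3 now gives $\|Z^{-1}\Delta Z^{-1*}\|=o_k(1)k$.

Therefore, with $b=\sqrt{k\tr\Xi}$, the largest singular values of $X^{-1}/b$ and of $Z^{-1}/\sqrt k$ differ by $o_k(1)$. Letting $\delta\to0$ and $k\to\infty$ slowly with $n$ proves (\ref{suff}).
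\end{proof}

\section{Proof of Lemma \ref{transfer} and Theorem \ref{gauss}}\label{s5}

\subsection{The energy comparison}

For a vector $o$ and $\Pi=\Pi(B,\eta)$ with $\eta\ge0$, define
\[
h(o;B,\eta):=\log(\eta^2+o\Pi o),\qquad\hat o:=\frac{\Pi^{1/2}o}{\sqrt{\eta^2+o\Pi o}}.
\]
Let $B+o'$ denote $B$ with the row $o'$ added. The rank one update formula gives
\begin{equation}\label{J}
h(o;B,\eta)-h(o;B+o',\eta)=J(o,o'):=-\log(1-\langle\hat o,\hat o'\rangle^2)=\sum_{q\ge1}\frac{\langle\hat o,\hat o'\rangle^{2q}}q .
\end{equation}
The kernel $J$ is symmetric, nonnegative and positive definite. For a signed measure $\mu$ on rows, we put
\[
\|\mu\|_{B,\eta}^2:=J(\mu,\mu)=\sum_{q\ge1}q^{-1}\|\mathcal M_q(\mu)\|_{HS}^2,\qquad\mathcal M_q(\mu):=\int\hat o^{\otimes2q}d\mu .
\]

\begin{defn}[Planted rows]
Let $\mathsf t$ be the law of a fresh row. Given weights $\rho_j\in[\eta_*^5,1]$, define the law $\mathsf p_r$ as follows. In a fresh row, choose $r$ distinct coordinates $j_1,\dots,j_r$ uniformly, and replace them by $g_l\,\eta_*^{-10}\rho_{j_l}^{-1/2}$. Here the $g_l$ are independent standard Gaussians conditioned on $|\log|g_l||\le1/a$.
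\end{defn}

The conditioning removes a negligible probability. For rows with any of these laws, $k\ge1$ and $\eta\le\eta_*^{-1}$, we have
\begin{equation}\label{range}
\E\,h(o;B_k,\eta)^2\le L^C .
\end{equation}
Indeed, $\log^+|\xi|$ has all moments. Moreover $o\Pi o\ge\langle o,v\rangle^2$ for a unit null vector $v$, and $\langle o,v\rangle$ has density at most $e^{L^C}$.

Outside an event of negligible probability, a fresh row has norm at most $\eta_*^{-1}$. By Lemma \ref{apriori}, the planted coordinates have $\Pi$-norm at least $\eta_*^{-7}$ outside such an event, if $3\le k\le\sqrt n$. So in the averages of $h$ and $\hat o^{\otimes2q}$ under $\mathsf p_r$, we may drop $\eta^2$ and the other coordinates, with an error of negligible mean.

\begin{lem}\label{energy}
Let $n^{1/4}\le m\le n$ and $3\le k\le m/2$. Let $\rho$ be a function of $B_m$, and let $\eta\in[0,\eta_*^{-1}]$ be deterministic. For fixed $r$,
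\[
\E\|\mathsf p_r-\mathsf t\|_{B_k,\eta}^2\le n^{-c}.
\]
\end{lem}

\begin{proof}
By (\ref{tail}), the likelihood ratio of one planted coordinate is at most $ne^{27\Lambda}$. Two random $r$-sets share $i$ elements with probability $O(n^{-i})$. Hence $f=d\mathsf p_r/d\mathsf t$ has second moment $e^{O(\Lambda)}=n^{o(1)}$.

Condition on $B_m$ and on an independent row $o$ with law $\mu\in\{\mathsf p_r,\mathsf t\}$. The function $h(o;B_{k-1},\eta)$ is symmetric in the last $m-k+1$ rows. Giving the last row the law $\mathsf p_r$ therefore amounts to multiplying by the average of $f$ over these rows. This average is $1+O(n^{-1/9})$ in $L^2$. By (\ref{J}) and (\ref{range}), $\E J(\mu,\mathsf p_r-\mathsf t)=O(n^{-c})$. Subtracting the two choices of $\mu$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{transfer}]
Take $m=n$, $\rho=1$ and $r=1$. With probability $1-o(1)$, $\bar\eta_K$ is one of the at most $L^C$ powers of $2$ in $[\eta_*^2,\eta_*^{-1}]$. A union bound gives $\|\mathcal M_1(\mathsf p_1)-\mathcal M_1(\mathsf t)\|_{HS}\to0$. The first matrix is $n^{-1}\sum_j\mathcal C(e_j)+o(1)$. The second is $\E_x\mathcal C(x)+o(1)$, since $\varphi$ is bounded in probability by Lemma \ref{sampling}.
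\end{proof}

\subsection{Stability of the profile}

Write $p_j(B)=P(B)_{jj}$ and $r_i(B)=G(B)_{ii}$. These numbers vary over many orders of magnitude. The next lemma shows that $p_j$ can nevertheless be predicted long before all rows are revealed.

\begin{lem}\label{profile}
For every $D$ there are $L\le K\le L^C$ and $m\in[n^{1/4},3n^{1/4}]$ with the following property. With probability $1-o(1)$, there is $\sigma>0$ such that
\[
e^{-2}\sigma\le p_j(B_K)/p_j(B_m)\le e^2\sigma\qquad\text{for all but $L^{-D}n$ indices }j.
\]
\end{lem}

\begin{proof}
Let $\delta$ be a large negative power of $L$, to be chosen last. Put $d=\delta^{-32}$ and $\delta'=(\delta/d)^{20}$.

\smallskip
\noindent{\it Choice of dimensions.} By (\ref{J}) and (\ref{range}), the sum of $\E\|\mathsf t\|_{B_k,0}^2$ over $3\le k\le\sqrt n$ telescopes and is at most $L^C$. So we can choose $K$ and $m$ such that $\E\|\mathsf t\|_{B,0}^2\le\delta'$ for every $B$ whose dimensions are within $10$ of those of $B_K$ or $B_m$. For the matrices used below, this implies
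\begin{equation}\label{angles}
\E\cos^2_{P(B)}(e_j,e_{j'})\lesssim\delta',\qquad\E\cos^2_{G(B)}(e_i,e_{i'})\lesssim\delta'\qquad(j\ne j',\ i\ne i').
\end{equation}
The first bound follows from Lemma \ref{energy} with $\rho=1$. The second cosine equals $\cos_{P(B^{(ii')})}(x_i,x_{i'})$ up to sign.

\smallskip
\noindent{\it Regularity.} Let $1\le A\le\delta^{-4}$. We claim that each of the vectors $q=p(B)$ and $q=r(B)$ has, with probability $1-O(A^{-1/4})$, a scale $t>0$ such that
\begin{equation}\label{reg}
\frac1n\sum_j(q_j/t)^{2a}\le A,\qquad\#\{j:(q_j/t)^a<1/A\}\le A^{-1/4}n .
\end{equation}
For $p$, take $\log t=-\ell(r(B))$, where $\ell$ is the level defined in Appendix \ref{app}. Since $G(B^{(j)})\ge G(B)$, (\ref{schur}) and Lemma \ref{tails} show that $(p_j/t)^{2a}$ has bounded mean on the event of Lemma \ref{apriori}. For a fresh column $y$, (\ref{angles}) gives $1+yG(B^{(j)})y\le2(1+yG(B)y)$ with probability $1-O(\delta')$. Also $\ell(r(B))\ge0$ outside a negligible event, since $\E\varphi(G(B))\lesssim\sqrt n$. Comparing medians by Lemma \ref{tails}, we get $\ell(r(B^{(j)}))\le\ell(r(B))+C/a$ with probability $1-O(\delta')$. Lemma \ref{tails} then gives $\P((p_j/t)^a<1/A)\lesssim A^{-1/2}$, and (\ref{reg}) follows from Markov's inequality. For $r$, take $\log t=-\ell(p(B))$ and argue in the same way with a fresh row.

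\smallskip
\noindent{\it Edge weights.} Write each entry as $x^s+x^e$, as follows. The variable $x^s$ is an entry conditioned on $x^2\le d^{-1/a}$. Independently, with probability $\P(x^2>d^{-1/a})\sim d/n$, we declare the position an \emph{edge} and replace $x^s$ by an entry conditioned on the opposite event. The change is $x^e$. Put $w_{ij}=(x^e_{ij})^2$. The positions of the edges are independent of all the $x^s$.

Let $T=B_{K-1}$ and $T'=B_{m-1}$, and fix $\sigma>0$. For an edge $(i,j)$ of $T'$, define
\[
p^\wedge_{ij}=\min\{p_j(T^{(i)}),\sigma p_j(T'^{(i)})\},\qquad r^\vee_{ij}=\max\{r_i(T^{(j)}),\sigma^{-1}r_i(T'^{(j)})\},\qquad
\phi_{ij}=\frac{w_{ij}p^\wedge_{ij}r^\vee_{ij}}{1+w_{ij}p^\wedge_{ij}r^\vee_{ij}} .
\]
We compute $\sum\phi_{ij}$ by rows and by columns.

\smallskip
\noindent{\it Row sums.} Call row $i$ \emph{nice} if it has at most $2d$ edges, and the vectors $x_i^s$ and $e_j$, for $j$ an edge, have pairwise cosines at most $\delta/(10d)$ for both $P(T^{(i)})$ and $P(T'^{(i)})$. For any vector $v$, the average over $j$ of $\cos^2(v,e_j)$ is at most the square root of the average of $\cos^2(e_j,e_{j'})$. So by (\ref{angles}), the expected number of edges in rows that are not nice is $O(\delta n)$.

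The number $1/r_i(T^{(j)})$ is the squared distance from $x_i$ to the line through $e_j$, in the seminorm of $P(T^{(i)})$. For a nice row it follows that
\begin{equation}\label{rowineq}
1/r_i(T^{(j)})\ge(1-\delta)\sum_{j'\ne j}w_{ij'}p_{j'}(T^{(i)}),
\end{equation}
and likewise for $T'$. Hence $1/r^\vee_{ij}\ge(1-\delta)\sum_{j'\ne j}w_{ij'}p^\wedge_{ij'}$, and $\sum_j\phi_{ij}\le1+2\delta$.

Let $S_+$ and $S_-$ be the sets of $j$ for which $p_j(T^{(i)})/(\sigma p_j(T'^{(i)}))$ is at least $e$ and at most $1/e$, respectively. Say that row $i$ has a \emph{tie} if three edges $j_1$, $j_2\in S_+$ and $j_3\in S_-$ each carry at least a tenth of $\sum_jw_{ij}p^\wedge_{ij}$. Then for $j=j_1$, both versions of (\ref{rowineq}) exceed the bound just used by a fixed fraction of this sum. So a nice row with a tie has $\sum_j\phi_{ij}\le1-c$.

\smallskip
\noindent{\it Column sums.} Fix $j$, and let $G=G(T^{(j)})$ and $W=\sum_iw_{ij}G_{ii}$. Apply (\ref{reg}) to $\diag G$ with $A=\delta^{-4}$, and put $t_0=tA^{-3/a}$. By (\ref{tail}),
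\[
\E\sum_i\min\{(x^s_{ij})^2G_{ii}/t_0,1\}\lesssim\frac1{dn}\sum_i(G_{ii}/t_0)^{2a}\le A^7/d\le\delta .
\]
Averaging over signs, we get $y_j^sGy_j^s\le t_0/\delta$ and $\max_i(x_{ij}^s)^2G_{ii}\le t_0$ with probability $1-O(\delta)$. With the same probability, some edge has $w_{ij}G_{ii}\ge tA^{-2/a}/4$. So $t_0/W$ is negligible. By (\ref{angles}), the edge directions are nearly orthogonal, as for nice rows. Also $1+y_jGy_j=1/p_j(T)\ge\sqrt n$, so $1/W$ is negligible. The matrix $G(T^{(ij)})$ is at most the corresponding submatrix of $G$. Thus, with probability $1-O(\delta)$, every edge of the column satisfies
\[
1/p_j(T^{(i)})\le\sum_{i'\ne i}w_{i'j}r_{i'}(T^{(j)})+C\delta W .
\]
The same holds for $T'$, and all edges of the column belong to $T'$ outside a negligible event. Taking maxima, $1/p^\wedge_{ij}\le\sum_{i'\ne i}w_{i'j}r^\vee_{i'j}+C\delta\sum_{i'}w_{i'j}r^\vee_{i'j}$. Therefore $\sum_i\phi_{ij}\ge1-C\delta$.

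\smallskip
\noindent{\it Conclusion.} There are fewer rows than columns. Comparing the two counts gives
\begin{equation}\label{tie}
\P(\text{row $1$ has a tie})\lesssim\delta\qquad\text{for each fixed }\sigma.
\end{equation}
The pair $(T^{(1)},T'^{(1)})$ has the law of $(B_K,B_m)$. Suppose the conclusion of the lemma fails for it. By Lemma \ref{apriori}, outside an event of probability $o(1)$ there is then $\sigma$ with $\log\sigma\in\mathbb Z$, $|\log\sigma|\le6\Lambda/a$, and $|S_\pm|\ge L^{-D}n/2$.

Suppose also that both profiles satisfy (\ref{reg}) with $A=(20L^D)^4$, and let $t$ be the scale of the first. Then $S_+$ and $S_-$ each contain $L^{-D}n/4$ indices with $(p^\wedge_{1j}/t)^a\in[A^{-4},A]$. Put $t_1=tA^{3/a}$. Ask that three edges at such indices, with one in $S_+$ and another in $S_-$, have $w_{1j}p^\wedge_{1j}\in[t_1,2t_1]$, and that the other edges contribute at most $4t_1$. This produces a tie. By (\ref{tail}) and (\ref{reg}), it has conditional probability at least $c(aL^{-D}A^{-8})^3$, a bound that does not depend on $\delta$. Now sum (\ref{tie}) over the at most $L^C$ values of $\sigma$, and take $\delta$ small enough. This shows that the failure has probability $o(1)$.
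\end{proof}

\subsection{Proof of Theorem \ref{gauss}}

Rename as $K'$ the integer $K$ given by Lemma \ref{profile}, for a large $D$. Let $\rho_j=\max\{p_j(B_m),\eta_*^5\}$, and define
\[
\mathcal Z_r(B,\eta):=\int h(o;B,\eta)\,(\mathsf p_r-\mathsf p_1)(do).
\]
By Lemma \ref{profile} and Jensen's inequality,
\[
\mathcal Z_r(B_{K'},0)\le\log r+C
\]
with probability $1-o(1)$, where $C$ is absolute. The exceptional indices contribute $o(1)$ by (\ref{range}), if $D$ is large.

We transport this bound to $(B_k,\bar\eta_K)$. Adding a fresh row $x$ changes $\mathcal Z_r$ by $-J(\mathsf p_r-\mathsf p_1,x)$. Since $J\ge0$, every restriction of $\mathsf t$ has norm at most $\|\mathsf t\|$. Splitting according to the sign and using Cauchy--Schwarz, we get
\[
\E_x|J(\mathsf p_r-\mathsf p_1,x)|\le2\|\mathsf p_r-\mathsf p_1\|\,\|\mathsf t\|.
\]
By Lemma \ref{energy}, the total change over the $K'-k\le L^C$ rows is negligible. Next, $\partial h/\partial\log\eta^2=1-\hat o\Pi\hat o$, so
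\[
\Big|\frac{\partial\mathcal Z_r}{\partial\log\eta^2}\Big|\le\|\Pi\|_{HS}\|\mathsf p_r-\mathsf p_1\|_{B_k,\eta}\le\sqrt{k+4K}\,\|\mathsf p_r-\mathsf p_1\|_{B_k,\eta},\qquad\eta\le\bar\eta_K .
\]
Integrate over $\eta\ge\eta_*^{50}$ and use Lemma \ref{energy}. Smaller $\eta$ contribute negligibly, by Lemma \ref{apriori}. Thus $\mathcal Z_r(B_k,\bar\eta_K)\le\log r+C$ with probability $1-o(1)$, for each fixed $r$.

Condition on $B_k$. Let $v$ be a multiple of $\Pi^{1/2}e_j/\sqrt{\rho_j}$ with $j$ uniform, normalized by $\E\log|v|^2=0$, and let $v_l$ be independent copies. By concavity, $\E_g\log|\sum g_lv_l|^2\ge\log\sum|v_l|^2+\E\log g_1^2$. Hence
\begin{equation}\label{finitevar}
\E\log\Big(\frac1r\sum_{l\le r}|v_l|^2\Big)\le C\qquad\text{for each fixed }r.
\end{equation}
We may pass to subsequences on which the preceding estimates hold almost surely for large $n$. The case $r=2$ bounds $\E|\log|v|^2|$, so we may also assume that $|v|^2$ converges in law on $(0,\infty)$. Replace $|v_l|^2$ by $|v_l|^2\wedge A$ in (\ref{finitevar}), and let $n\to\infty$ and then $r\to\infty$. The negative part of the logarithm is uniformly integrable, since $\P(\max_l|v_l|^2<e^{-s})\le(C/s)^r$. The law of large numbers gives $\lim_n\E(|v|^2\wedge A)\le e^C$ for every $A$. So the limit law has finite mean.

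Let $\mathcal S=\E[vv^*;|v|^2\le A_n]$, where $A_n\to\infty$ slowly. Given the $v_l$, the vector $r^{-1/2}\sum g_lv_l$ is Gaussian with covariance $r^{-1}\sum v_lv_l^*$. As $n\to\infty$ and then $r\to\infty$, this covariance approaches $\mathcal S$ in Hilbert--Schmidt norm, and its trace approaches $\tr\mathcal S$. The tensors $\mathcal M_q$ of a Gaussian direction are continuous for this convergence. Indeed, their inner products depend on the Gram matrix of two independent Gaussian vectors, whose cumulants are traces of products of the covariances.

By Lemma \ref{energy}, each $\mathcal M_q(\mathsf t)$ is therefore within $o(1)$ of the corresponding tensor for the direction of $N(0,\mathcal S)$. Every mixed moment of the statistics (\ref{stat}) is a contraction of these tensors, and it is a bounded multilinear function of them in Hilbert--Schmidt norm. The statistics are bounded, so the theorem follows with $\Pi^{1/2}g\sim N(0,\mathcal S/\tr\mathcal S)$. \qed

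\section{Proof of Theorem \ref{rect}}\label{s6}

We use the function $f_R$ and the variable $Y$ of Lemma \ref{shape}. The following estimate rules out cancellations in $xRx$.

\begin{lem}\label{nocluster}
Let $R$ be admissible and $\omega=\E\cos_R^2(x,x')$ for two fresh rows. As $n\to\infty$ and then $\omega\to0$, we have $\varphi(R)=(1+o(1))f_R(\lambda(R))+o(1)$.
\end{lem}

\begin{proof}
Recall that $Y+c_g=\E_x\log g_x^2$, where the $g_x$ are standard Gaussians with correlations $\cos_R(x,x')$. The Hermite expansion gives $\E Y^2\lesssim\omega$. Call a sample of $16$ rows good if its correlation matrix is at least $1/2$. It is bad with probability $q\lesssim\omega$. Split $Y+c_g=\E[\frac1{16}\sum_i\log g_{x_i}^2]$ according to this event. The Cauchy--Schwarz and Jensen inequalities give
\[
\big(\E e^{-2(Y+c_g)}\big)^2\le\E\Big[\prod_{i\le16}|g_{x_i}|^{-(1-q)/2}\,\Big|\,\text{good}\Big]\,\E|g_x|^{-8q}\le C .
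\]
Since $\log f_R$ is $1$-Lipschitz, Lemma \ref{shape} and uniform integrability finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rect}]
Write $\Pi(\eta)=\Pi(B,\eta)$. For $\eta'\le\eta$ and $t=(\eta'/\eta)^2$,
\begin{equation}\label{Piratio}
\Pi(\eta')=\Pi(\eta)^{1/2}\big(t+(1-t)\Pi(\eta')\big)\Pi(\eta)^{1/2}.
\end{equation}
So for $\eta=\bar\eta_K$, Lemma \ref{transfer} gives
\begin{equation}\label{tr2}
\E_x\frac{x\Pi(\eta')x}{x\Pi(\eta)x}=\frac1n\sum_j\frac{\Pi(\eta')_{jj}}{\Pi(\eta)_{jj}}+o(1).
\end{equation}
We estimate the right side by $\Pi(\eta)_{jj}^{-1}=1+y_jR(B^{(j)*},\eta)y_j$, noting that $\kappa(B^{(j)*},\eta)=\kappa(B^{(j)},\eta)+k-1$. Moreover $\eta_M(B^{(j)})\le\eta_M(B)$ and $\bar\eta_K(B)\le\eta_{4K+1}(B^{(j)})$, and these bounds do not depend on $y_j$.

(2) Take $\eta'=\eta_M$ and $\eta=\bar\eta_K$. If $M$ is large, then with probability $1-\delta$, $B$ and most of the matrices $B^{(j)*}$ are regular. By (\ref{pin}) for $B^{(j)*}$ and Markov's inequality, the right side of (\ref{tr2}) is then bounded below. The ratio on the left is at most $1$ and equals $t\,xR(B,\eta')x/xR(B,\eta)x$. The last quotient has bounded mean logarithm, by (\ref{pin}) for $B$. Hence $t$ is bounded below.

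(1) Take $\eta'=0$ and $\eta=\bar\eta_M$. By Lemma \ref{apriori}, we may replace $R(B^{(j)*},0)$ by $R(B^{(j)*},\eta_*^2)$. On the range in question, $\kappa(B^{(j)*},\cdot)$ stays in $[k-1,k+4M]$. By (\ref{pin}), the right side of (\ref{tr2}) is $1-o_k(1)$. This proves the second statement in (\ref{PiP}).

Similarly, $1-\cos_P^2(e_j,e_{j'})=p_j(B^{(j')})/p_j(B)=1-o_k(1)$, by (\ref{pin}) for $B^{(jj')*}$ and $B^{(j)*}$. Lemma \ref{transfer} gives $\E_{x,x'}\cos^2_P(x,x')=o_k(1)$. By what we just proved, the same holds for the forms $\Pi(\eta_M)$ and $\Pi(\eta_M/M)$. Their ratio is bounded by $M^2$, so their values of $\lambda$ differ by $o_k(1)$. Lemmas \ref{nocluster}, \ref{slope} and \ref{shape}(3), with $\beta=1$, now yield
\begin{equation}\label{linear}
\varphi(R(B,\eta_M/M))\le M^{-2}\varphi(R(B,\eta_M))+o_k(1).
\end{equation}
By Lemma \ref{sampling}, $\varphi(R(B,\eta_M))$ has $L^2$ norm at most $M+2+o(1)$, so we may take expectations. Apply this to the minors $B^{(i)}$, and use (\ref{schur}) and $\eta_M(B)\le\eta_M(B^{(i)})$. We obtain $M^2\E\kappa(B,\eta_M/M)\le M+3$ for large $k$. Subtracting $\kappa(B,\eta_M)=M$ gives
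\[
\E\sum_m\Big(\frac{\eta_M^2}{s_m(B)^2+\eta_M^2/M^2}-\frac{\eta_M^2}{s_m(B)^2+\eta_M^2}\Big)\le3 .
\]
All terms are nonnegative, so $\eta_M^2\|G\|\le\sqrt M$ with probability $1-O(M^{-1/2})$. But $\eta_M^2\tr G\ge M$, and $M$ is arbitrary. This proves $\|G\|=o_k(1)\tr G$.

For fixed $M$ it follows that $\eta_M^2\|G\|=o_k(1)$, and hence $\eta_M^2\tr G=M+o_k(1)$. Finally, $|xB^+|^2\le2\eta_M^{-2}(x\Pi(\eta_M)x-xPx)$ when $\eta_M^2\|G\|\le1$. This gives the second statement in (\ref{stable}).
\end{proof}

\appendix
\section{Proof of Lemma \ref{apriori} and Theorem \ref{local}}\label{app}

\subsection{Basic tools}

\begin{lem}\label{psi}
Let $\psi(t)=-n\log\E\cos(\sqrt{2t}\,x_{11})$. Then $\psi(1)=1+O(a)$, and $t\psi'(t)/\psi(t)=a(1+O(\varepsilon))$ for $|\log t|\le100\Lambda/a$.
\end{lem}

\begin{proof}
Let $\nu=H'e^{-H}$ be the density of $\log|\xi|$ on a half-line $[u_0,\infty)$. Assumption \ref{assm} gives $|\nu'|+|\nu''|\lesssim H'\nu$. For $I(u)=1-\E\cos(e^{-u}\xi)$, we have
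\[
I'(u)=\int_{u_0-u}^\infty(1-\cos e^v)\nu'(u+v)\,dv+O(e^{-2u})=-\nu(u)\big(1+O(H'(u))\big).
\]
Here the term $1$ on $v>0$ gives $-\nu(u)$, and the oscillating term on $v>0$ is integrated by parts once. Integration yields $I=e^{-H}(1+O(H'))$. In the stated range, $H'=2a(1+O(\varepsilon))$ and $I\le n^{-1+o(1)}$.
\end{proof}

We redefine $\psi$ outside this range so that the estimate on $t\psi'/\psi$ holds on $(0,\infty)$. For a nonzero vector $q\ge0$, define
\[
\Psi_q(t):=\frac1n\sum_j\psi(tq_j),
\]
and define the \emph{level} $\ell(q)$ by $\Psi_q(e^{-\ell(q)})=1$. We call $R\ge0$ \emph{admissible} if $\|R\|\le\eta_*^{-10}$ and $\ell(\diag R)\ge-10\Lambda/a$. The constant $10$ may be replaced by $11$ below.

Let $w\sim N(0,R)$ and $w^2=(w_j^2)_j$. We have $e^{-txRx}=\E_we^{i\sqrt{2t}\langle x,w\rangle}$. So for $\|R\|\le\eta_*^{-10}$ and $t\le\eta_*^{-20}$,
\begin{equation}\label{fourier}
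\E_xe^{-txRx}=(1+O(e^{-\Lambda}))\,\E_we^{-\Psi_{w^2}(t)}+O(e^{-L^2}).
\end{equation}

\begin{lem}\label{tails}
Let $R$ be admissible with level $\ell=\ell(\diag R)$. Then
\begin{align*}
\P(xRx>e^\ell A^{1/a})&\lesssim A^{-1/2},&&1\le A\le e^\Lambda,\\
\P(xRx<e^\ell A^{-1/a})&\lesssim e^{-A^{1/3}/2}+A^{-1/(4a)}+e^{-L^2},&&1\le A\le e^{5\Lambda}.
\end{align*}
\end{lem}

\begin{proof}
For the first bound, use (\ref{fourier}) and $1-e^{-\Psi}\le\Psi$. For the second, take $t=e^{-\ell}A^{1/a}$, and give the index $j$ a weight proportional to $\psi(tR_{jj})$. By Markov's inequality, outside an event of probability $O(A^{-1/(4a)})$, half of the weight lies on indices with $w_j^2\ge A^{-1/(2a)}R_{jj}$. Then $\Psi_{w^2}(t)\ge A^{1/3}/2$.
\end{proof}

The next lemma is the source of the threshold.

\begin{lem}\label{slope}
For any $q$, let $f(s)=n\int_0^\infty e^{-t-\Psi_q(te^s)}dt$. Then $0\le-f'/f\le1$. Uniformly in $q$ and $s$,
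\[
-f'/f\le\beta+o(1)\ \text{ where }f\ge e^{-\Lambda},\qquad-f'/f\ge\beta-o(1)\ \text{ where }f\le e^{\Lambda}.
\]
\end{lem}

\begin{proof}
Write $\Psi(t)=\Psi_q(te^s)$ and $y=a\Psi(1)$. Let $t$ have density proportional to $e^{-t-\Psi(t)}$. Integration by parts gives $-f'/f=\E[t\Psi'(t)]=1-\E t$. We have $t\Psi'(t)=(1+o(1))y$ for bounded $\log t$. The corresponding upper bound holds for all $t\le1$, and the lower bound for all $t\ge1$.

Fix $\delta>0$. If $y\le1-\delta$, the law of $t$ is asymptotically Gamma$(1-y)$. So $-f'/f=y+o(1)$ and $\log f=L-y/a+O_\delta(1)$. If $y\ge1-\delta$, stochastic comparison with Gamma$(\delta)$ gives $-f'/f\ge1-\delta-o(1)$. Thus $-f'/f=\min\{y,1\}+o(1)$. Since $L-y/a=L(1-y/\theta_n)$, and $f$ decreases while $y$ increases with $s$, both claims follow.
\end{proof}

For $w\sim N(0,R)$, put $g_x=\langle x,w\rangle/\sqrt{xRx}$ and $c_g=\E_w\log g_x^2$, an absolute constant. Define
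\[
F(w):=n\int_0^\infty e^{-t-\Psi_{w^2}(t)}dt,\qquad Y(w):=\E_x\log g_x^2-c_g=\lambda(ww^*)-\lambda(R)-c_g .
\]
By Jensen's inequality, $\E Y=0$ and $\E Y^2+\E e^Y\le C$.

\begin{lem}\label{shape}
\begin{itemize}
\item[(1)] If $\|R\|\le\eta_*^{-10}$, then $\varphi(R)=(1+o(1))\E F(w)+o(1)$. In particular, $\varphi(R)=o(n)$ implies $\ell(\diag R)\ge0$.
\item[(2)] For admissible $R$, there is a translate $f_R$ of the function in Lemma \ref{slope} with $q=\diag R$, unchanged by rescaling $R$, such that with probability $1-O(n^{-8})$,
\[
F(w)=(1+o(1))f_R\big(\lambda(R)+Y+o(1+|Y|)\big)+O(n^{-5}).
\]
\item[(3)] If $R\ge R'$ are admissible, then $f_{R}(s)=(1+o(1))f_{R'}\big(s+o(1+\lambda(R)-\lambda(R'))\big)+O(n^{-5})$.
\end{itemize}
\end{lem}

\begin{proof}
Part (1) follows by integrating (\ref{fourier}) against $e^{-t}$.

Let $\mathbf e$ be a standard exponential variable, and define $U_q$ by $\Psi_q(e^{-U_q})=\mathbf e$. Then $F(w)=n\E_{\mathbf e}[1-\exp(-e^{-U_{w^2}})]$. Let $p=\diag R$, and restrict to the event $n^{-20}p\le w^2\le L^3p$, which has probability $1-O(n^{-8})$. Use $\log y=\int_0^\infty(e^{-t}-e^{-ty})\,dt/t$ and (\ref{fourier}) for the matrix $ww^*$. This gives
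\begin{equation}\label{lamw}
\lambda(ww^*)=\E_{\mathbf e}U_{w^2}+c_g-c_1+o(1),
\end{equation}
where $c_1$ is Euler's constant. The range $|\log t|>20\Lambda/a$ contributes negligibly, by Lemma \ref{tails} and the bounded density. We define
\[
f_R(s):=n\E_{\mathbf e}\big[1-\exp(-e^{-(U_p-\E U_p+s+c_1)})\big].
\]

We claim that, for $q'\le q$ and $|\log\mathbf e|\le C\log L$,
\begin{equation}\label{rigid}
U_q-U_{q'}=(1+O(\varepsilon\log L))\,(\ell(q)-\ell(q')).
\end{equation}
Along the segment from $q'$ to $q$, the derivative of $U$ is an average of the nonnegative derivatives of $\log q_j$. The weights are proportional to $tq_j\psi'(tq_j)$, with $t=e^{-U}$. By Lemma \ref{psi}, the normalized weights differ from those at $\mathbf e=1$ by factors $1+O(\varepsilon\log L)$. This proves (\ref{rigid}). For large $C$, the remaining values of $\mathbf e$ change $\E U_q-\ell(q)$ by $o(1)$. They change $F$ and $f_R$ by a factor $1+o(1)$ and a term $O(n^{-5})$.

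Apply (\ref{rigid}) to $w^2\le L^3p$, and put $\Delta=\ell(L^3p)-\ell(w^2)$. By Jensen's inequality, $\ell(p)-\ell(w^2)$ is at most three times a weighted average of $|\log(w_j^2/p_j)|$. So $\E\Delta\lesssim\log L$. By (\ref{lamw}), it follows that $\Delta\lesssim\log L+|Y|$ and $\lambda(R)=\E U_p+O(\log L)$. Hence the centered variables $U_{w^2}-\E_{\mathbf e}U_{w^2}$ and $U_p-\E U_p$ differ by $o(1+|Y|)$, which proves (2). Part (3) follows in the same way from (\ref{rigid}) for the two diagonals.
\end{proof}

\begin{lem}[Sampling]\label{sampling}
Let $B$ have $N=n+O(1)$ i.i.d. rows of any law, and define $\varphi$ with that law. Suppose $K\ge1$ is fixed and $\kappa(B,0+)\le K$ almost surely. Then $\varphi_K:=\varphi(R(B,\eta_K(B)))$ satisfies $\E\varphi_K\ge K-o(1)$ and $\E\varphi_K^2\le(K+2)^2+o(1)$.
\end{lem}

\begin{proof}
Add one row to get $B'$. Each row minor of $B'$ has a value of $\eta_K$ at least $\eta_K(B')$. By (\ref{schur}),
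\[
K\le\sum_i\frac1{1+x_iR(B'^{(i)},\eta_K(B'^{(i)}))x_i},
\]
and taking expectations gives the first bound. Now add two rows to get $B''$. Then $\eta_K(B)\le\eta'':=\eta_{K+2}(B'')$. So for each new row, $(1+x_iR(B,\eta_K(B))x_i)^{-1}\le\Pi(B''^*,\eta'')_{ii}$. The diagonal entries of this matrix are exchangeable and add up to $K+2$. Multiplying the two inequalities and taking expectations gives the second bound.
\end{proof}

\subsection{Proof of the a priori bounds and the local law}

\begin{proof}[Proof of Lemma \ref{apriori}]
Let $B=B_k$, and take all resolvents at $\eta_*$. Removing a row decreases $\varphi$. So by (\ref{schur}), for each matrix below,
\begin{equation}\label{first}
\E[\kappa;\ \varphi\le1/n]\lesssim1/n .
\end{equation}
By Lemma \ref{tails}, $\ell(\diag R)\ge\Lambda/(4a)$ implies $\varphi(R)\le1/n$.

We now ignore events of negligible probability. Since $\kappa(B^{(j)*})\ge k-1\ge1$, (\ref{first}) shows that $R(B^{(j)*})$ has level at most $\Lambda/(4a)$. Lemma \ref{tails}, applied to $R(B^{(j)*})+1$, and (\ref{schur}) give $\Pi(B)_{jj}\ge\eta_*^{1/2}$. Thus $R(B)_{jj}\ge\eta_*^{-3/2}$ for half of the indices, and $R(B)$ has level at least $\Lambda/a$. By (\ref{first}), $\kappa(B)<1/2$, which gives $\|G(B)\|\le\eta_*^{-2}$. The second claim follows from (\ref{schur}), since $|y_j|\le\eta_*^{-1}$.
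\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Put $\omega=K_0^{-1/4}$. Use the grid of levels $K$ with ratio $1+\omega$, starting at $\max\{K_0,\kappa(B,0+)\}$. By Lemma \ref{sampling}, $\E(\varphi_K-K)^2\lesssim K$. Chebyshev's inequality and monotonicity in $\eta$ give $\varphi=(1+O(\omega))\kappa$ for all the $\eta$ in question, with probability $1-O(\omega)$. This proves (1).

For a fresh row $x$, let $R_x=R-Rx^*xR/(xRx)$. This is the resolvent, on $x^\perp$, of the matrix obtained by projecting all rows of $B$ on $x^\perp$. The projection increases $\kappa$ by at most $1$. Lemma \ref{sampling} for the projected matrix therefore gives, with probability $1-O(\omega)$ and for all these $\eta$,
\begin{equation}\label{down}
\E_x\varphi(R_x)\le(1+C\omega)\varphi(R).
\end{equation}
We call $B$ regular if both estimates hold. Then $R$ is admissible. Suppose $\beta>0$, and define $s$ by $f_R(s)=\varphi(R)$. We claim that
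\begin{equation}\label{claim}
|\lambda(R)-s|\le C\sqrt\omega/\beta+o(1).
\end{equation}
Together with Lemmas \ref{slope} and \ref{shape}(3), this gives (\ref{pin}).

Let $\E_F$ be the expectation under the law of $w$ tilted by $F(w)$. For $t>0$, multiplying the density of $w$ by $\sqrt{1+t}\,e^{-tg_x^2/2}$ gives a centered Gaussian law with covariance between $R_x$ and $R$. By Lemma \ref{shape}(1) and (\ref{down}),
\[
\E_x\E_Fe^{-tg_x^2/2}\le(1+C\omega)(1+t)^{-1/2}.
\]
Insert this into $\log g^2=\int_0^\infty(e^{-t/2}-e^{-tg^2/2})\,dt/t$ for $t\ge\omega$, and use the trivial bound $1$ for $t<\omega$. We obtain
\[
\E_FY\ge-C\sqrt\omega .
\]

Let $\Delta=\lambda(R)-s$, and let $\mathcal H=\E_F\log(F/\E F)\ge0$ be the relative entropy. By Lemmas \ref{slope} and \ref{shape}(2),
\[
F(w)\le\varphi(R)\exp\big(-\beta(\Delta+Y)+o(1+|\Delta|+|Y|)\big)
\]
outside a set of tilted probability $O(n^{-4})$. That set contributes $o(1)$ below, because $F\le n$ and $\E Y^2\le C$. Hence
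\[
\mathcal H\le-\beta\Delta+C\sqrt\omega+o(1+|\Delta|+\E_F|Y|).
\]
The entropy inequality gives $\E_FY_+\le\mathcal H+\log\E e^{Y_+}$, so $\E_F|Y|\le2\mathcal H+C$. Thus $\Delta\le C\sqrt\omega/\beta+o(1)$.

Conversely, suppose $\Delta\le-t$ for a fixed $t>0$. The same two lemmas give
\[
\E F\ge(1-o(1))\,\varphi(R)\,e^{\beta t}\,\E[e^{-\beta Y};|Y|\le A]
\]
for every fixed $A$. Since $\E Y=0$ and $\E Y^2\le C$, the last expectation is at least $1-O(1/A)$. This contradicts $\E F=(1+o(1))\varphi(R)$, and (\ref{claim}) is proved.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ALY} A. Aggarwal, P. Lopatto and H.-T. Yau. GOE statistics for L\'evy matrices. \emph{J. Eur. Math. Soc.} 23 (2021).
\bibitem{BLX} Z. Bao, J. Lee and X. Xu. Phase transition for the smallest eigenvalue of covariance matrices. arXiv:2308.09581.
\bibitem{BBM} G. Ben Arous, L. Bogachev and S. Molchanov. Limit theorems for sums of random exponentials. \emph{Probab. Theory Related Fields} 132 (2005).
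\bibitem{BG} C. Bordenave and A. Guionnet. Localization and delocalization of eigenvectors for heavy-tailed random matrices. \emph{Probab. Theory Related Fields} 157 (2013).
\bibitem{CL} Z. Che and P. Lopatto. Universality of the least singular value for sparse random matrices. \emph{Electron. J. Probab.} 24 (2019).
\bibitem{DY} X. Ding and F. Yang. A necessary and sufficient condition for edge universality at the largest singular values of covariance matrices. \emph{Ann. Appl. Probab.} 28 (2018).
\bibitem{Ed} A. Edelman. Eigenvalues and condition numbers of random matrices. \emph{SIAM J. Matrix Anal. Appl.} 9 (1988).
\bibitem{GW} B. G\"artner and E. Welzl. A simple sampling lemma: analysis and applications in geometric optimization. \emph{Discrete Comput. Geom.} 25 (2001).
\bibitem{HL} J. Heiny and M. Louvaris. Spectrum of non-Hermitian self-normalized random matrices with heavy tails. arXiv:2611.17064.
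\bibitem{Ho} D. Holcomb. The random matrix hard edge: rare events and a transition. arXiv:1610.05367.
\bibitem{LY} J. O. Lee and J. Yin. A necessary and sufficient condition for edge universality of Wigner matrices. \emph{Duke Math. J.} 163 (2014).
\bibitem{Lo} M. Louvaris. Universality of the least singular value and singular vector delocalisation for L\'evy non-symmetric random matrices. arXiv:2204.06399.
\bibitem{RR} J. Ram\'irez and B. Rider. Diffusion at the random matrix hard edge. \emph{Comm. Math. Phys.} 288 (2009).
\bibitem{Sc} I. J. Schoenberg. Positive definite functions on spheres. \emph{Duke Math. J.} 9 (1942).
\bibitem{TV} T. Tao and V. Vu. Random matrices: the distribution of the smallest singular values. \emph{Geom. Funct. Anal.} 20 (2010).
\bibitem{Ti} K. Tikhomirov. The limit of the smallest singular value of random matrices with i.i.d. entries. \emph{Adv. Math.} 284 (2015).
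\bibitem{Wa} J. W\"astlund. Replica symmetry of the minimum matching. \emph{Ann. of Math.} 175 (2012).
\end{thebibliography}

\end{document}
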